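# Gluing Coulomb branches without a polarisation or a mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** Teleman showed that the mass-deformed Coulomb branch of $(G,V\oplus V^*)$ is glued from two charts along an Euler class, and that its quantisation is glued along a $\Gamma$-class. We extend both theorems to every anomaly-free symplectic representation, with no mass parameter. This gives an explicit flat quantisation of every noncotangent Coulomb branch of Braverman–Dhillon–Finkelberg–Raskin–Travkin. We also prove uniqueness theorems, and deduce that these Coulomb branches have symplectic singularities.

## 1. Introduction

Let $G$ be a connected complex reductive group and $M$ a symplectic representation. For $M=V\oplus V^*$ (*cotangent type*), the Coulomb branch and its quantisation were defined in [BFN].

Teleman's main theorem [T1, Theorem 1] assumes cotangent type and adjoins a mass parameter scaling $V$. It says that the functions on the Coulomb branch are those functions on the pure gauge Coulomb branch which stay regular after translation by an Euler section $\varepsilon_V$. The quantum version [T1, Theorem 4] replaces translation by conjugation with $\Gamma_V$. These statements can fail at zero mass, and they have no meaning without $V$.

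### The best previous results

*Cotangent type.*

- Gannon and Webster [GW] replaced the mass by a "gluability" condition on the weights of $V$. Chan, Chan and Lam [CCL] reproved the gluing formula using shift operators.
- Klyuev [Kl] described the quantised algebra by residue conditions. This applies for generic or formal masses, and at zero mass if no weight is half a root.
- Bellamy [Bel] proved that these Coulomb branches have symplectic singularities.

*General $M$.*

- Commutative Coulomb branch rings were constructed in [BDFRT] and, differently, by Teleman [T2], who describes his rings by Weyl descent from the torus. See also Bielawski–Foscolo [BF].
- Ginzburg [Gi] notes that the ring objects involved are equivariant for loop rotation, which yields an abstract deformation. Dedushenko and Resnick [DR] derive shift operators by physical methods.
- Shen, Su and Xiong [SSX] define a quantisation when $G=G_1\times G_2$ and $M$ is of cotangent type for each factor. They identify its classical analogue with the ring of [BDFRT] when one factor is semisimple, and note that no explicit quantisation is available in general.

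### What is new

For **every** $G$ and **every** anomaly-free $M$, at **zero mass**, we prove the following.

- **Theorem A.** A two-chart gluing formula for the ring $A(G,M)$ of [BDFRT].
- **Theorem B** (the main result). The quantum gluing formula defines a flat quantisation of $A(G,M)$. It is characterised by its abelianisation and leading terms, and it equals the algebra of [BFN] in cotangent type.
- **Corollary C.** $\operatorname{Spec}A(G,M)$ has symplectic singularities.

Examples outside the scope of [T1, GW, Kl, SSX] include $(SL_2,\mathrm{Sym}^3\mathbb C^2)$, $(SL_6,\Lambda^3\mathbb C^6)$ and $(E_7,\mathbf{56})$. Theorem B also covers the massless cotangent cases excluded in [Kl].

Theorem A is close in spirit to the Weyl descent of [T2], but concerns a differently defined ring. We do not compare with the ring of [T2], and we do not treat $K$-theory.

Several ideas are borrowed. Twisted Weyl actions appear in [T2, BF, SSX], and reduction to rank one in [BFN]. Residue conditions go back to [GKV]. The spaces $\mathcal H(\eta,\eta')$ of §5 are modelled on Webster's wall-crossing category [We].

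## 2. Statements

### 2.1. Notation

Fix a maximal torus $T$, with character lattice $X$, cocharacter lattice $\Lambda$ and Weyl group $W$. Fix a $W$-invariant Euclidean norm on $\Lambda_{\mathbb R}$. Let $T^\vee=\operatorname{Hom}(\Lambda,\mathbb C^\times)$, and let $\Pi$ be the product of the positive roots. Weights of $M$ are counted with multiplicity. For a root $\alpha$ put
$$\alpha^\perp=\{\lambda\in\Lambda:\alpha(\lambda)=0\},\qquad \rho_\alpha=\sum_{\text{weights }\chi\in\mathbb Q_{>0}\alpha}\chi,\qquad a_\alpha=\rho_\alpha(\alpha^\vee).$$

The representation $M$ is *anomaly-free* if $\pi_4G\to\pi_4Sp(M)$ vanishes. By [BDFRT, Prop. 4.1.1], this means that $\sum_\chi\chi(\alpha^\vee)^2\in4\mathbb Z$ for all $\alpha$. Weights outside $\mathbb Q\alpha$ with $\chi(\alpha^\vee)\ne0$ come in quadruples $\pm\chi,\pm s_\alpha\chi$. So the condition says that **every $a_\alpha$ is even**. We assume this throughout.

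Call $\alpha$ *divisible* if $\alpha\in2X$. If $\alpha$ is not divisible, then $\bigoplus_{\chi\in\mathbb Q\alpha}M_\chi$ is a symplectic representation of $PGL_2$. Its multiplicities are therefore even, and $4\mid a_\alpha$. In both cases
$$\rho_\alpha=\tfrac12a_\alpha\,\alpha\in2X.\tag{1}$$

### 2.2. The abelian algebra

Let $S=\mathbb C[\mathfrak t][\hbar]$, with fraction field $Q$. The group $\widehat W=\Lambda\rtimes W$ acts on $\Lambda_{\mathbb R}$, and on $S$ with $t_\lambda(\chi)=\chi-\chi(\lambda)\hbar$. Let $\mathcal D=\bigoplus_\lambda Qz^\lambda$ be the algebra of difference operators, with $z^\lambda f=t_\lambda(f)z^\lambda$.

A *half* of $M$ is a multiset $N$ such that $N\sqcup-N$ is the multiset of nonzero weights. It need not be $W$-stable. It is *pointed* if no two of its members are negatively proportional. Pointed halves always exist: take the weights positive on a generic cocharacter.

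Put $[\chi]_\lambda=\prod(\chi-n\hbar)$, the product over $n\in\frac12+\mathbb Z$ between $0$ and $\chi(\lambda)$. Define
$$E^\pm_\lambda=\prod_{\chi\in N,\ \pm\chi(\lambda)<0}[\chi]_\lambda,\qquad \Gamma_N=\prod_{\chi\in N}\hbar^{\chi/\hbar}\,\Gamma\!\left(\frac\chi\hbar+\frac12\right).$$
We use three bases of $\mathcal D$:
$$z_+^\lambda=z^\lambda,\qquad z_-^\lambda=\Gamma_N^{-1}z^\lambda\Gamma_N,\qquad r^\lambda=E^+_\lambda z_+^\lambda=E^-_\lambda z_-^\lambda .$$
The subalgebra $\mathcal T=\bigoplus Sr^\lambda$ is the quantised Coulomb branch of $(T,M)$ [BFN, §4], up to the sign convention for $\hbar$.

If $N'$ is obtained by negating $F\subset N$, then conjugation by $\Gamma_F$ identifies the two algebras $\mathcal T$, by
$$r^\lambda_{N'}\longmapsto(-1)^{\sum_{\chi\in F}\max(\chi(\lambda),0)}\,r^\lambda_N.\tag{2}$$
So $\mathcal T$, with its lines $\mathbb Cr^\lambda$, is independent of $N$.

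We write $S_0,Q_0,\mathcal T_0,\mathcal D_0$ for the analogous objects at $\hbar=0$. There $z_+^\lambda=\prod_{\chi\in N}\chi^{\chi(\lambda)}z_-^\lambda$, which is Teleman's Euler translation.

A *lift* of $w\in W$ is an automorphism of $\mathcal T$ which acts as $w$ on $S$ and sends each $r^\lambda$ into $\mathbb C^\times r^{w\lambda}$. Lifts exist by (2), and they form a $T^\vee$-torsor. The same holds for $\mathcal T_0$, so lifts to $\mathcal T$ and to $\mathcal T_0$ correspond bijectively.

An action of $W$ by lifts is *admissible* if each $s_\alpha$ fixes $r^\lambda$ for all $\lambda\in\alpha^\perp$. The stabiliser $W_\lambda$ then fixes $r^\lambda$.

**Proposition 1.** *An admissible action exists, and it is unique up to conjugation by $T^\vee$.*

Fix such an action, and extend it to $\mathcal D$ and $\mathcal D_0$. Fix a pointed half $N$. Then $E_\lambda^+$ and $E_\lambda^-$ are coprime, both in $S$ and in $S_0$.

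### 2.3. Classical gluing

Let $k_\alpha=\min(1,a_\alpha/4)$, and let $\Phi_N$ be the set of roots positively proportional to a member of $N$. Put
$$\zeta_\pm^\lambda=z_\pm^\lambda\prod_{\alpha\in\Phi_N}\alpha^{\mp k_\alpha\alpha(\lambda)}\in\mathcal D_0 .$$
The exponents are integers, because $k_\alpha=\frac12$ only for divisible $\alpha$.

Let $R_\alpha$ be the local ring of $S_0$ at $(\alpha)$. Comparing orders along $\alpha$ gives
$$R_\alpha[\zeta_+]\cap R_\alpha[\zeta_-]=\bigoplus_\lambda\alpha^{-k_\alpha|\alpha(\lambda)|}R_\alpha r^\lambda ,\tag{3}$$
where $R_\alpha[\zeta_\pm]=\bigoplus_\lambda R_\alpha\zeta_\pm^\lambda$. If $a_\alpha\le2$, the two rings on the left coincide, and $s_\alpha$ acts on this ring $R_\alpha[\zeta]$.

Define ideals $I_\alpha$ as follows.

- If $a_\alpha\le2$, then $I_\alpha$ is the ideal of the fixed locus of $s_\alpha$ in $\operatorname{Spec}R_\alpha[\zeta]$, with the next exception.
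- If $a_\alpha=0$ and $\alpha$ is divisible, the fixed locus has two components. Then $I_\alpha$ is the ideal of one of them, chosen $W$-equivariantly. We show in §7 that this is possible.
- If $a_\alpha\ge4$, then $I_\alpha=(\alpha)$.

The two chart rings are
$$P_\pm=S_0[\Pi^{-1}][\zeta_\pm]\ \cap\ \bigcap_\alpha R_\alpha[\zeta_\pm][I_\alpha/\alpha].$$

**Theorem A.** *There is an isomorphism of $S_0^W$-algebras $A(G,M)\cong(P_+\cap P_-)^W$.*

### 2.4. Quantum gluing

A *matter wall* is a hyperplane $H=\{\chi=n\}\subset\Lambda_{\mathbb R}$ with $\chi\in N$ and $n\in\frac12+\mathbb Z$. Let $m_H$ be the number of pairs $(\chi,n)$ giving $H$. A *root wall* is a hyperplane $\{\alpha=k\}$ with $k\in\mathbb Z$.

We identify a wall with the prime divisor $\chi-n\hbar$ or $\alpha-k\hbar$ of $S$, and write $R_H$ for its local ring. For a root wall, $s_H\in\widehat W$ denotes the reflection in $H$.

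Call a root wall *blocked* if $m_H>0$, and *free* otherwise. The wall $\{\alpha=k\}$ is blocked exactly when $k$ is odd and $\alpha/2$ is a weight. In that case $m_H$ counts the weights $j\alpha/2$ with $j>0$ odd, so $m_H\equiv a_\alpha\pmod2$. Hence
$$m_H\ge2\quad\text{for every blocked wall }H.\tag{4}$$

Let $\mathcal E=\mathcal D\rtimes W$. It is graded by $\widehat W$, and it acts on $\mathcal D$ by $(fw)\cdot f'=f\,w(f')$.

A *reflection* in a free wall $H$ is an element $\sigma\in\mathcal E$ of degree $s_H$ with $\sigma^2=1$. If $\sigma$ and $u\sigma$ are reflections, then $u\,s_H(u)=1$, so $u|_H=\pm1$. Call them equivalent if $u|_H=1$.

**Proposition 2.** *Each free wall $H$ has exactly two classes of reflections. One can choose a class $\sigma_H$ for each $H$ so that $\sigma_{\{\alpha=0\}}\sim s_\alpha$, and so that conjugation by $r^\lambda w$ takes $\sigma_H$ to $\sigma_{t_\lambda wH}$.*

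Fix such a choice. Let $\mathcal P_\pm$ consist of the operators $f=\sum g_\lambda z_\pm^\lambda$ satisfying three conditions.

- **(R1)** The $g_\lambda$ have at most simple poles, and only along root walls.
- **(R2)** Along a free wall $H$, the coefficients of $f-\sigma_H\cdot f$ are regular.
- **(R3)** Along a blocked wall $H$, $g_\lambda$ is regular unless $H$ separates $0$ from $\lambda$.

Put $\Delta_\lambda=\prod_{\alpha(\lambda)>0}\prod_{k=0}^{\alpha(\lambda)-1}(\alpha-k\hbar)$. A subalgebra $\mathcal A'\subset\mathcal D^W$ has the *monopole property* if the following hold.

- **(M1)** If $\sum f_\mu r^\mu\in\mathcal A'$ and $f_\mu=0$ for $|\mu|>|\lambda|$, then $f_\lambda\in\Delta_\lambda^{-1}S$.
- **(M2)** For all $\lambda$ and $p\in S^{W_\lambda}$, the algebra $\mathcal A'$ contains an element
$$m_{\lambda,p}=\sum_{w\in W/W_\lambda}w\big(p\,\Delta_\lambda^{-1}r^\lambda\big)+(\text{terms with }|\mu|<|\lambda|).$$

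We use the same definition at $\hbar=0$.

**Theorem B.** *Let $\mathcal A=(\mathcal P_+\cap\mathcal P_-)^W$.*

1. *$\mathcal A$ is a subalgebra of $\mathcal D^W$ with the monopole property. It is free over $\mathbb C[\hbar]$ and, up to isomorphism, independent of all choices.*
2. *$\mathcal A/\hbar\mathcal A\cong A(G,M)$.*
3. *Let $\mathcal A'\subset\mathcal D^W$ be any subalgebra with the monopole property such that $\mathcal T\subset S\mathcal A'$. Then $\mathcal A'=\mathcal A$ for a suitable choice of the $\sigma_H$. In particular, if $M$ is of cotangent type, $\mathcal A$ is the quantised Coulomb branch of [BFN].*

**Corollary C.** *With the resulting Poisson bracket, $\operatorname{Spec}A(G,M)$ has symplectic singularities.*

**Recovering [T1, Theorems 1 and 4].** Take the group $G\times\mathbb C^\times$, with $\mathbb C^\times$ scaling $V$, and let $N$ be the weights of $V$. This half is pointed and $W$-stable, and no weight is proportional to a root. We may take the permutation action, $I_\alpha=(\alpha,z^{\alpha^\vee}-1)$ and $\sigma_{\{\alpha=k\}}=z^{k\alpha^\vee}s_\alpha$.

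The $+$ charts are then those of $M=0$. The $-$ charts are their transforms by $\varepsilon_V$ and $\Gamma_V$. Restricting to cocharacters of $G$ gives Teleman's theorems, with his mass shifted by $\hbar/2$.

**Example.** Let $G=SL_2$, $M=\mathrm{Sym}^3\mathbb C^2$ and $N=\{\tau,3\tau\}$, where $\alpha=2\tau$. Then $s_\alpha$ exchanges $x=z$ with
$$y=(\tau+\tfrac\hbar2)(3\tau+\tfrac\hbar2)(3\tau+\tfrac{3\hbar}2)(3\tau+\tfrac{5\hbar}2)\,z^{-1}.$$
The walls $\tau\in\frac12+\mathbb Z$ are blocked, and one can take
$$m_{\alpha^\vee,p}=\frac{p(\tau)}{2\tau(2\tau-\hbar)}\,x+\frac{p(-\tau)}{2\tau(2\tau+\hbar)}\,y .$$
Theorem A gives the Coulomb branch $(\mathbb C\times\mathbb C^\times)/(\mathbb Z/2)$.

### 2.5. Two elementary facts

**(F1)** Suppose $\mathcal A'$ has the monopole property. By induction on the norm, it is spanned by the $m_{\lambda,p}$. So an inclusion between two such algebras is an equality.

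Each $S^{W_\lambda}$ is free over $S^W$, so $\mathcal A'$ is a free left $S^W$-module. By Galois descent and flatness, $S\mathcal A'\cong S\otimes_{S^W}\mathcal A'$. This module satisfies (M1), and its $W$-invariants are $\mathcal A'$. It is free over $S$, hence is the intersection of its localisations at height one primes. All of this also holds at $\hbar=0$.

**(F2)** For a $W$-orbit $o$ of divisible roots, the character
$$\theta_o(\lambda)=(-1)^{\sum_{\alpha\in o/\pm}\alpha(\lambda)/2}$$
is a $W$-invariant element of $T^\vee$. Non-proportional divisible roots $\alpha,\gamma$ are orthogonal, since $\alpha(\gamma^\vee)\gamma(\alpha^\vee)\in4\mathbb Z$. So for divisible $\gamma$, we have $\theta_o(\gamma^\vee)=-1$ exactly when $\gamma\in o$.

## 3. Proof of Proposition 1

Call a lift of $s_\alpha$ *good* if it fixes $r^\lambda$ for all $\lambda\in\alpha^\perp$. A conjugate of a good lift by any lift is good. By (2), we may compute with any half.

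Take the half consisting of the weights in $\mathbb Q_{>0}\alpha$ and the weights positive on a generic element of $\alpha^\perp$. The second set is $s_\alpha$-stable. So (2) gives the good lift
$$r^\lambda\longmapsto(-1)^{\max(-\rho_\alpha(\lambda),0)}\,r^{s_\alpha\lambda}.$$
Its square multiplies $r^\lambda$ by $(-1)^{\rho_\alpha(\lambda)}$, which is $1$ by (1).

Two good lifts of $s_\alpha$ differ by a character $\lambda\mapsto c^{\alpha(\lambda)}$. Conjugation by $t\in T^\vee$ changes a lift by $\lambda\mapsto t(\alpha^\vee)^{-\alpha(\lambda)}$. The simple coroots are linearly independent, so any two systems of good lifts of a set of simple reflections are $T^\vee$-conjugate.

This proves uniqueness, and shows that all good lifts are involutions. It also shows that each braid relation need only be checked for one choice of good lifts $\tilde s_i,\tilde s_j$.

Let $L$ be the Levi subgroup with simple roots $\alpha_i,\alpha_j$. If $M|_L$ is of cotangent type, choose a $W_L$-stable half. The lifts $r^\lambda\mapsto r^{w\lambda}$ are then good and satisfy the relation.

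Otherwise $M|_L$ has an irreducible symplectic summand, on which the connected centre $Z(L)^\circ$ acts trivially. The only semisimple groups of rank two with an irreducible symplectic representation are
$$SL_2\times SL_2,\qquad SL_2\times PGL_2,\qquad Sp_4 .$$
For each of them, the kernels of the two simple roots span the cocharacter lattice. Since $\Lambda$ surjects onto the cocharacter lattice of $L/Z(L)^\circ$, we get $\Lambda=\alpha_i^\perp+\alpha_j^\perp$.

Let $m$ be the order of $s_is_j$, and put $t=(\tilde s_i\tilde s_j)^m\in T^\vee$. In the factorisation $t=\tilde s_i\,(\tilde s_j\tilde s_i\cdots\tilde s_j)$, the second factor is a conjugate of $\tilde s_i$ or $\tilde s_j$. So it is a good lift of $s_i$, and $t$ is trivial on $\alpha_i^\perp$. Splitting off the last letter instead shows that $t$ is trivial on $\alpha_j^\perp$. Hence $t=1$.

The resulting action is admissible, since every reflection is conjugate to a simple one. ∎

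## 4. Proof of Proposition 2

Call $\eta\in\Lambda_{\mathbb R}$ *regular* if it lies on no matter wall. Lattice points are regular. For regular $\eta,\eta'$ let $d(\eta,\eta')=\sum m_HH$, summed over the walls separating them.

Define $\bar d$ in the same way, with $m_H-2$ in place of $m_H$ on blocked walls. Both $d$ and $\bar d$ are $\widehat W$-equivariant. By (4), $\bar d$ satisfies the triangle inequality. Put $\phi_\eta=\frac12\bar d(0,\eta)$.

The nonzero homogeneous elements of $\mathcal E$ form a group $\mathcal M$. Define
$$\operatorname{div}(fr^\lambda w)=\operatorname{div}f+\tfrac12d(0,\lambda),$$
and let $v_H$ denote the coefficient of $H$ in this divisor.

We have $r^\lambda r^\mu=p\,r^{\lambda+\mu}$ with $p=E_\lambda^+\,t_\lambda(E_\mu^+)/E^+_{\lambda+\mu}$. The factors of $p$ correspond to the pairs $(\chi,n)$ whose wall is crossed twice by the path $0\to\lambda\to\lambda+\mu$. Thus $2\operatorname{div}p=d(0,\lambda)+d(\lambda,\lambda+\mu)-d(0,\lambda+\mu)$, and therefore
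$$\operatorname{div}(gg')=\operatorname{div}g+g(\operatorname{div}g')\qquad(g,g'\in\mathcal M).\tag{5}$$

**Lemma 3.** *Let $H$ be free and $\eta\in H$ regular. There are exactly two reflections $\pm\sigma$ in $H$ with $\operatorname{div}\sigma=\phi_\eta-s_H\phi_\eta$.*

*Proof.* Modulo integral divisors,
$$\phi_\eta-s_H\phi_\eta=\tfrac12\big(\bar d(0,\eta)-\bar d(s_H0,\eta)\big)\equiv\tfrac12d(0,s_H0).$$
Since $S$ is factorial, some $g\in\mathcal M$ of degree $s_H$ has this divisor, and $g$ is unique up to $\mathbb C^\times$. By (5), $\operatorname{div}g^2=0$. So $g^2\in\mathbb C^\times$, and we rescale $g$. ∎

Thus each free wall has exactly two classes. Conjugation by a unit of $R_H$ preserves them. So $\widehat W$ acts on the pairs (free wall, class): to apply $x$ to a class at $H$, conjugate by any $g\in\mathcal M$ of degree $x$ with $v_{xH}(g)=0$.

It suffices to show that the stabiliser of $H$ fixes both classes. Every root wall is conjugate to some $\{\alpha=0\}$, or to $\{\alpha=1\}$ with $\alpha$ divisible.

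**The wall $\{\alpha=0\}$.** Its stabiliser consists of the $t_\lambda w$ with $\lambda\in\alpha^\perp$ and $w\alpha=\pm\alpha$. By admissibility, such $r^\lambda w$ commute with $s_\alpha$. So the classes of the elements $s_\alpha$ extend equivariantly.

**A free wall $H=\{\alpha=1\}$ with $\alpha$ divisible.** Its stabiliser is generated by $s_H$, the $t_\lambda$ with $\lambda\in\alpha^\perp$, and the $s_\gamma$ with $\gamma(\alpha^\vee)=0$. Take $\sigma=q^{-1}r^{\alpha^\vee}s_\alpha$ as in Lemma 3. The divisor of $q$ is supported on matter walls. The element $s_H$ fixes the class of $\sigma$, since we may conjugate by $\sigma$ itself.

For $\lambda\in\alpha^\perp$, write $r^\lambda\sigma(r^\lambda)^{-1}=u\sigma$. By (5),
$$\operatorname{div}u=(1-s_H)\operatorname{div}r^\lambda+(t_\lambda-1)\operatorname{div}\sigma .$$
No wall parallel to $H$ occurs here, so $u$ is a unit at the prime $(\alpha,\hbar)$. At $\hbar=0$, the element $r^\lambda$ commutes with $q$, $r^{\alpha^\vee}$ and $s_\alpha$. So $u\equiv1\pmod\hbar$, and the constant $u|_H=\pm1$ equals $1$.

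The element $s_\gamma$ commutes with $r^{\alpha^\vee}s_\alpha$, so $s_\gamma\sigma s_\gamma=(q/s_\gamma q)\,\sigma$. The sign $(q/s_\gamma q)|_H$ equals $(-1)^n$, where $n$ is the order of $q|_H$ along $\gamma=0$. We must show that $n$ is even.

Since $\sigma^2=1$, the function $q^2$ agrees on $H$ with $(r^{\alpha^\vee}s_\alpha)^2$, whose divisor is $d(0,\alpha^\vee)$. The subspace $\{\alpha=1,\gamma=0\}$ passes through $\alpha^\vee/2$. So $2n$ counts the $\chi\in N$ with
$$\chi\in\mathbb Q\alpha+\mathbb Q\gamma,\qquad \chi(\alpha^\vee)\text{ odd}.$$
That is, $4n=\dim M'$, where $M'$ is the sum of the weight spaces of $M$ satisfying these two conditions.

Neither $\alpha+\gamma$ nor $\alpha-\gamma$ is a root. Indeed, the pairing of $\alpha$ with such a coroot would be even, and also equal to $2|\alpha|^2/(|\alpha|^2+|\gamma|^2)\in(0,2)$. So $M'$ is a symplectic representation of $SL_2\times SL_2$.

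Its summands $\mathrm{Sym}^i\otimes\mathrm{Sym}^j$ have $i$ odd. They also have $j$ odd, for otherwise $\alpha/2$ would be a weight and $H$ would be blocked. Such a summand has dimension divisible by $4$. It is orthogonal, so it has even multiplicity. Hence $8\mid\dim M'$, and $n$ is even. ∎

## 5. Proof of Theorem B(1)

Put $\widetilde{\mathcal A}=\mathcal P_+\cap\mathcal P_-$. The polynomials $E^\pm_\lambda$ are coprime, and they are units along free walls. So $\widetilde{\mathcal A}$ consists of the operators $\sum f_\lambda r^\lambda$ that satisfy (R1)–(R3) in the basis $r^\lambda$. In particular it contains $\mathcal T$, and it does not depend on $N$.

By §4, two systems $(\sigma_H)$ differ by at most one sign for each $W$-orbit of divisible roots. The automorphisms $\theta_o$ of (F2) change these signs. Together with Proposition 1, this proves independence of choices.

### 5.1. Closure under multiplication

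Let $H$ be a free wall with equation $\beta$. Put
$$\partial_H=\beta^{-1}(1-\sigma_H),\qquad \mathcal N_H=R_H+R_H\partial_H .$$
This is a ring, since $\partial_H^2=0$ and $\partial_Hu=s_H(u)\partial_H+(u-s_Hu)/\beta$. It consists of the $a+b\sigma_H$ with $\beta a,\ \beta b,\ a+b\in R_H$, so it depends only on the class of $\sigma_H$.

Let $\mathcal L_H=\sum\mathcal N_Hg$, summed over $g\in\mathcal M$ with $v_H(g)=0$. Equivalently, $h\in\mathcal L_H$ when $h$ has at most a simple pole along $H$ and $(1-\sigma_H)h$ has none.

For regular $\eta,\eta'$, let $\mathcal H(\eta,\eta')$ be the set of $h=\sum_{x\in\widehat W}h_x\in\mathcal E$ such that:

- **(a)** $h\in\mathcal L_H$ for every free wall $H$;
- **(b)** at every other prime divisor of $S$, each nonzero $h_x$ satisfies
$$\operatorname{div}h_x\ \ge\ \tfrac12\bar d(\eta,x\eta')+\phi_\eta-x\phi_{\eta'} .$$

We claim that
$$\mathcal H(\eta,\eta')\,\mathcal H(\eta',\eta'')\subset\mathcal H(\eta,\eta'').\tag{6}$$
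Condition (b) for a product follows from (5) and the triangle inequality. For (a), let $v_H(g)=0$ and $H'=g^{-1}H$. Proposition 2 gives $g\mathcal N_{H'}g^{-1}=\mathcal N_H$. Hence $\mathcal N_H\,g\,\mathcal L_{H'}\subset\mathcal L_H$, which proves (6).

So $\mathcal H=\mathcal H(0,0)$ is a ring. It contains $S$, $W$ and the Demazure operators $\alpha^{-1}(1-s_\alpha)$.

Let $\mathbf e=|W|^{-1}\sum_w w$. Comparing (a) and (b) with (R1)–(R3) shows that, for $f\in\mathcal D$,
$$f\in\widetilde{\mathcal A}\iff f\mathbf e\in\mathcal H .$$
Thus $\widetilde{\mathcal A}$ is a left $\mathcal H$-module. For $f,f'\in\mathcal A$ we have $ff'\mathbf e=(f\mathbf e)(f'\mathbf e)$, so $\mathcal A$ is an algebra.

### 5.2. Property (M1)

Let $f\in\mathcal A$ be supported in $|\mu|\le|\lambda|$, and suppose $f_\lambda$ has a pole along $H$. If $H$ is blocked, it separates $0$ from $\lambda$ by (R3).

Suppose $H$ is free. If $\lambda\in H$, we may take $\sigma_H=r^\lambda s_\alpha(r^\lambda)^{-1}$. This fixes $r^\lambda$, and (R2) then forces $f_\lambda$ to be regular. So $\lambda\notin H$, and (R2) gives $f_{s_H\lambda}\ne0$. Hence $|s_H\lambda|\le|\lambda|$, which means that $H$ contains $0$ or separates $0$ from $\lambda$.

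In all cases the equation of $H$ divides $\Delta_\lambda$. The poles are simple, so (M1) holds.

### 5.3. Property (M2)

Three kinds of elements are immediate from the definitions.

- $1\in\mathcal H(\eta,\eta')$ whenever $\bar d(0,\eta')=\bar d(0,\eta)+\bar d(\eta,\eta')$.
- $\partial_H\in\mathcal H(\eta,\eta)$ if $\eta$ lies on the free wall $H$ and $\sigma_H$ is the representative from Lemma 3.
- $b_\lambda^{-1}r^\lambda\in\mathcal H(\lambda,0)$, where $b_\lambda$ is the product of the equations of the blocked walls separating $0$ from $\lambda$.

The case $\lambda=0$ of (M2) is trivial, so let $\lambda\neq0$. Consider the segment $\delta+t\lambda$, $\epsilon\le t\le1-\epsilon$, with $\epsilon$ small and $\delta$ generic and much smaller. It crosses exactly the walls that strictly separate $0$ from $\lambda$, one at a time.

Let $H_1,\dots,H_m$ be the free walls crossed, in order, at points $\eta_1,\dots,\eta_m$. Write their equations $\beta_i$, and the factors of $b_\lambda$, as $\alpha-k\hbar$ with $\alpha(\lambda)>0$. Take the representative of $\sigma_{H_i}$ attached to $\eta_i$. By (6),
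$$h=\partial_{H_1}\cdots\partial_{H_m}\,b_\lambda^{-1}r^\lambda\in\mathcal H .$$
So $f=h\cdot1$ lies in $\widetilde{\mathcal A}$. It equals $(\beta_1\cdots\beta_mb_\lambda)^{-1}r^\lambda$ plus terms supported at the points
$$\mu=s_{H_{i_1}}\cdots s_{H_{i_k}}\lambda,\qquad i_1<\dots<i_k,\quad k\ge1.$$

We claim that $|\mu|<|\lambda|$. Fold the segment successively at $\eta_{i_k},\dots,\eta_{i_1}$, each time reflecting the part beyond that point. This gives a broken line from near $0$ to near $\mu$, with velocities in $W\lambda$ and total time $1-2\epsilon$. For small $\epsilon$, the lattice point $\mu$ therefore lies in the convex hull of $W\lambda$.

Let $n(\mu)$ be the number of root walls strictly separating $0$ from $\mu$. This function is $W$-invariant. The broken line makes only $n(\lambda)-k$ crossings of root walls, so $n(\mu)<n(\lambda)$. Thus $\mu\notin W\lambda$, and the claim follows.

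Choose the positive roots so that $\lambda$ is dominant, and let $\Pi_\lambda$ be the product of those vanishing on $\lambda$. The operator $\partial_{w_0}=\sum_w w\circ\Pi^{-1}$ is a product of Demazure operators, so it lies in $\mathcal H$. We have $\Delta_\lambda=\beta_1\cdots\beta_m\,b_\lambda\,\Pi/\Pi_\lambda$. Hence
$$m_{\lambda,p}=|W_\lambda|^{-1}\,\partial_{w_0}\cdot(\Pi_\lambda\,p\,f)\in\mathcal A$$
has the form required by (M2). Freeness over $\mathbb C[\hbar]$ follows from (F1). ∎

## 6. Proof of Theorem B(3)

Put $\mathcal B=S\mathcal A'$ and $\mathcal B_H=R_H\mathcal B$. Let $\mathcal H'$ be the ring of elements of $\mathcal E$ that preserve $\mathcal B$. It contains $W$, the Demazure operators and $\mathcal A'\mathbf e$. It also contains $\mathcal T$, because $\mathcal T\mathcal B=\mathcal T\mathcal A'\subset\mathcal B\mathcal A'=\mathcal B$. Consequently
$$r^\lambda w\cdot\mathcal B_H\subset\mathcal B_{t_\lambda wH},\quad\text{with equality if $H$ is free.}\tag{7}$$
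By (F1), it suffices to choose the $\sigma_H$ so that $\widetilde{\mathcal A}\subset\mathcal B_H$ for every root wall $H$. At all other primes, the inclusion follows from $\mathcal T\subset\mathcal B$.

**The wall $H=\{\alpha=1\}$, with $\alpha$ divisible.** Put $\beta=\alpha-\hbar$ and $\kappa=r^{\alpha^\vee}s_\alpha$. Start with $h=m_{\alpha^\vee,1}\mathbf e\in\mathcal H'$. Its component of degree $s_H$ is $b\kappa$ with $v_H(b)=-1$.

For $x\notin\{1,s_H\}$ and $u\in S$, replace $h$ by $uh-h\,x^{-1}(u)$. This kills $h_x$ and multiplies each $h_y$ by $u-yx^{-1}(u)$. For $y\in\{1,s_H\}$, the element $yx^{-1}$ does not fix $H$ pointwise. So for generic linear $u$ this factor is a unit along $H$. After finitely many such steps, only the degrees $1$ and $s_H$ remain.

Let $\mathcal O$ be the ring of elements of $Q+Q\kappa$ that preserve $\mathcal B_H$. Then $\kappa\in\mathcal O$, and $\mathcal O\cap Q=R_H$ because $\mathcal B_H$ is free. We have shown that $\beta^{-1}(\kappa-c)\in\mathcal O$ for some $c\in Q$. It follows that $c\in R_H$, and we may take $c$ to be $s_H$-invariant. Then
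$$\big(\beta^{-1}(\kappa-c)\big)^2=\beta^{-2}(c^2-\kappa^2),\qquad\text{so}\qquad c^2\equiv\kappa^2\pmod{\beta^2}.$$
Here $v_H(\kappa^2)=m_H$. There are two cases.

- If $H$ is blocked, then $\beta\mid c$, so $\beta^{-1}\kappa\in\mathcal O$.
- If $H$ is free, write $\kappa=u\sigma$ with $\sigma$ a reflection. Then $u\equiv\pm c\pmod\beta$. After changing the sign of $\sigma$ if necessary, $\beta^{-1}(1-\sigma)\in\mathcal O$.

**Free walls.** Each free wall $H$ has a class $\sigma_H$ such that $\partial_H$ preserves $\mathcal B_H$. This follows from (7), the Demazure operators and the case just treated. The class is unique, because $\beta^{-1}$ does not preserve $\mathcal B_H$. By (7), these classes satisfy the conditions of Proposition 2, and we use them to define $\widetilde{\mathcal A}$. For $f\in\widetilde{\mathcal A}$, both $\beta f$ and $f-\sigma_H\cdot f$ lie in $R_H\mathcal T$. Hence
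$$2f=\partial_H\cdot(\beta f)+(f-\sigma_H\cdot f)\in\mathcal B_H .$$

**Blocked walls.** We need $\beta^{-1}r^\lambda\in\mathcal B_H$ whenever $H$ separates $0$ from $\lambda$. For $H=\{\alpha=1\}$, apply $\beta^{-1}\kappa$ to $r^{s_H\lambda}$. For $H=\{\alpha=k\}$ with $k>1$ odd, choose $\mu$ with $\alpha(\mu)=k-1$, and apply $r^\mu$ to $(\alpha-\hbar)^{-1}r^{\lambda-\mu}$, using (7). By (5), both results are unit multiples of $\beta^{-1}r^\lambda$.

This proves $\mathcal A'=\mathcal A$.

Finally, let $M=V\oplus V^*$, and use the half given by $V$ with the permutation action. Localisation embeds the algebra $\mathcal A'$ of [BFN] in $\mathcal D^W$. It identifies $S\mathcal A'$ with the torus-equivariant homology of their space $\mathcal R$, which contains $\mathcal T$ [BFN, §5, Remark 5.23]. The filtration by $G[[t]]$-orbits gives the monopole property ([BFN, §6(i)]; see also [Kl, §3]). So $\mathcal A'=\mathcal A$. ∎

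## 7. Proofs of Theorems A and B(2)

Call a subalgebra $A\subset\mathcal D_0^W$ a *Coulomb ring* if it has the monopole property and satisfies the following locality condition.

- **(L)** $\mathcal T_0\subset S_0A\subset\mathcal T_0[\Pi^{-1}]$, and for each root $\alpha$ the ring $R_\alpha A$ is graded by $\Lambda/\mathbb Z\alpha^\vee$.

Both theorems follow from the next three propositions.

**Proposition 4.** *Every Coulomb ring equals $(P_+\cap P_-)^W$ for some $W$-equivariant choice of the ideals $I_\alpha$. All such choices give isomorphic $S_0^W$-algebras.*

*Proof.* Fix a root $\alpha$. Write $s=s_\alpha$, $R=R_\alpha$, $B=RA$, and
$$C=R[\zeta_+][I_\alpha/\alpha]\cap R[\zeta_-][I_\alpha/\alpha].$$
We show that $B^s=C^s$.

Put $\ell=2$ and $\nu=\alpha^\vee$ if $\alpha$ is divisible. Otherwise put $\ell=1$ and choose $\nu$ with $\alpha(\nu)=1$. Then $\Lambda=\alpha^\perp\oplus\mathbb Z\nu$. Set
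$$x=r^\nu,\qquad y=s(x),\qquad O=R^s[r^\lambda:\lambda\in\alpha^\perp].$$
Note that $R=R^s\oplus\alpha R^s$, and that $B\cap Q_0=R$ by (M1).

*Step 1: two elements of $B^s$.* The ring $B$ contains $\mathcal T_0$ and is stable under $\alpha^{-1}(1-s)$. So $x+y$ and $(x-y)/\alpha$ lie in $B^s$. If $\ell=1$, put
$$g_0=(x-y)/\alpha,\qquad g_1=x+y .$$

If $\ell=2$, put $g_1=(x-y)/\alpha$. The component of $m_{\nu,1}$ supported on $\mathbb Z\alpha^\vee$ lies in $B^s$. Subtracting an $R^s$-multiple of $g_1$ and dividing by a unit of $R^s$ gives
$$g_0=(x+y-c)/\alpha^2\in B^s$$
for some $c\in Q_0$. Then $c\in B^s\cap Q_0=R^s$. Moreover
$$\frac{c^2-4xy}{\alpha^2}=g_1^2-\alpha^2g_0^2-2cg_0\in B\cap Q_0=R.\tag{8}$$
The polynomial $xy$ has order $a_\alpha$ along $\alpha$. If $a_\alpha>0$, then (8) gives $c\in\alpha R\cap R^s=\alpha^2R^s$, and we take $c=0$.

*Step 2: $B^s=O[g_0,g_1]$.* Let $f\in B^s$ be homogeneous for $\Lambda/\mathbb Z\alpha^\vee$. Choose $\lambda$ in its support with $\alpha(\lambda)=n\ell\ge0$ maximal. Then $\lambda$ has maximal norm in the support, so $f_\lambda\in\alpha^{-n\ell}R$ by (F1).

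If $n=0$, then $f\in O$. If $n>0$, consider
$$r^{\lambda-n\nu}g_0^n\qquad\text{and}\qquad r^{\lambda-n\nu}g_0^{n-1}g_1 .$$
Their $r^\lambda$-coefficients are $u\alpha^{-n\ell}$ and $u\alpha^{1-n\ell}$, for one unit $u\in R$. Subtracting an $R^s$-combination of them kills $f_\lambda$, and by invariance it kills $f_{s\lambda}$. Now use induction on $n$.

*Step 3: $C^s=O[g_0,g_1]$.* If $a_\alpha\ge4$, then $C=\bigoplus\alpha^{-|\alpha(\lambda)|}Rr^\lambda$ by (3). This ring is graded, contains $g_0$ and $g_1$, and satisfies the bound used in Step 2. So Step 2 applies to it.

In the other three cases we show that $C=RO[g_0,g_1]$, which suffices.

- If $a_\alpha=0$ and $\ell=1$, then $R[\zeta]=RO[x,y]$ and $I_\alpha=(\alpha,x-y)$. The claim follows.
- If $a_\alpha=2$, then $\ell=2$, $R[\zeta]=RO[x/\alpha,y/\alpha]$ and $I_\alpha=(\alpha,(x+y)/\alpha)$. The claim follows.
- If $a_\alpha=0$ and $\ell=2$, then $R[\zeta]=RO[x,y]$ and $xy\in R^\times$. By (8), the fixed locus $\{\alpha=0,\ x=y\}$ has the two components $x=\pm c/2$. Take $I_\alpha=(\alpha,x-c/2)$ and put $\xi=(x-c/2)/\alpha$. The claim follows from (8) and the identities
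$$2\xi=g_1+\alpha g_0,\qquad xg_0=\xi^2+\frac{xy-c^2/4}{\alpha^2}.$$

In the last case $B=C$. This ring determines the component, because $c/\alpha\notin B$. So the components are chosen $W$-equivariantly. By (F2), any two equivariant choices differ by a product of the $\theta_o$.

*Step 4: conclusion.* Since $E_\lambda^+$ and $E_\lambda^-$ are coprime,
$$S_0[\Pi^{-1}][\zeta_+]\cap S_0[\Pi^{-1}][\zeta_-]=\mathcal T_0[\Pi^{-1}].$$
By (F1) and (L), $A$ consists of the $W$-invariant elements of this ring that lie in $R_\alpha A$ for every $\alpha$. By Steps 2 and 3, these are exactly the invariant elements of $P_+\cap P_-$. ∎

**Proposition 5.** *$A(G,M)$ is isomorphic to a Coulomb ring.*

*Proof.* We use three facts from [BDFRT, §§4.1–4.2].

- $A=A(G,M)$ is commutative, and equals $H^*_{G[[t]]}(\mathrm{Gr}_G,\mathcal F)$ for a ring object $\mathcal F$.
- $\mathcal F$ is the $!$-pullback of a universal twisted ring object on $\mathrm{Gr}_{Sp(M)}$, untwisted by a square root of the determinant line bundle.
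- In cotangent type, this construction gives the ring object of [BFN2].

Let $i:\mathrm{Gr}_T\to\mathrm{Gr}_G$ be the inclusion. The product on $i^!\mathcal F$ is the restriction of the product on $\mathcal F$ [BFN2, §2(vi)]. So push-forward is a ring homomorphism
$$i_*:H_T^*(\mathrm{Gr}_T,i^!\mathcal F)\longrightarrow H^*_T(\mathrm{Gr}_G,\mathcal F)=S_0\otimes_{S_0^W}A .$$

Since $M|_T$ is of cotangent type, the costalks of $\mathcal F$ at the points $t^\lambda$ are one-dimensional. For the same reason the source of $i_*$ is $\mathcal T_0$, up to a scalar $2$-cocycle on $\Lambda$ coming from the choice of square root.

By the localisation theorem, $i_*$ is injective and becomes an isomorphism after inverting $\Pi$. Its source is therefore commutative. So the cocycle is symmetric, hence a coboundary, and the source is $\mathcal T_0$.

Let $L_\alpha$ be the Levi subgroup with roots $\pm\alpha$. After localising at $(\alpha)$, the target of $i_*$ becomes the cohomology with supports in $\mathrm{Gr}_{L_\alpha}$. The components of $\mathrm{Gr}_{L_\alpha}$ are indexed by $\Lambda/\mathbb Z\alpha^\vee$. This proves (L).

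The $!$-restriction of $\mathcal F$ to an orbit $\mathrm{Gr}^\lambda$ has rank one, and the stabiliser is connected. So it is a shifted constant sheaf. Its $T$-equivariant cohomology is free over $S_0$, with $W$-invariants $S_0^{W_\lambda}$.

Filter $\mathrm{Gr}_G$ by the closed sets $\bigcup_{|\lambda|\le c}\mathrm{Gr}^\lambda$. The connecting maps vanish over $Q_0$ by localisation. Their targets are free by induction, so they vanish. Thus $A$ is filtered, with one graded summand $S_0^{W_\lambda}$ for each orbit.

The class $i_*r^\lambda$, restricted to $\mathrm{Gr}^\lambda$ and then to $t^\lambda$, is the tangent Euler class $\Delta_\lambda$ times a generator. This has two consequences. First, $W_\lambda$ fixes $r^\lambda$. The natural action of $W$ on $\mathcal T_0$ is therefore admissible, and by Proposition 1 we may assume it is our fixed action. Second, the class $p\in S_0^{W_\lambda}$ localises to $\sum_{w\in W/W_\lambda}w(p\,\Delta_\lambda^{-1}r^\lambda)$. This gives (M1) and (M2). ∎

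**Proposition 6.** *$\mathcal A/\hbar\mathcal A$ is a Coulomb ring.*

*Proof.* By (R1) we may set $\hbar=0$ in $\widetilde{\mathcal A}$, and the image lies in $\mathcal T_0[\Pi^{-1}]$.

Let $\lambda$ run over the dominant cocharacters and $p$ over a basis of $S_0^{W_\lambda}$. The elements $m_{\lambda,p}$ form a $\mathbb C[\hbar]$-basis of $\mathcal A$, and their leading terms stay independent at $\hbar=0$. So $A=\mathcal A/\hbar\mathcal A$ embeds in $\mathcal D_0^W$ and has the monopole property.

Take dual bases $u_i,u_i'$ of $S$ over $S^W$ for the pairing $\partial_{w_0}(uu')$. Then $1=\sum u_i\partial_{w_0}u_i'$ in $\mathcal H$. Hence $\widetilde{\mathcal A}=S\mathcal A$. So $S_0A$ is the reduction of $\widetilde{\mathcal A}$, and it contains $\mathcal T_0$.

Let $f\in\widetilde{\mathcal A}$, and let $f'$ be its part supported on one coset of $\mathbb Z\alpha^\vee$. Then $f'$ satisfies (R1)–(R3) along the walls $\{\alpha=k\}$, since their reflections preserve that coset. Multiply $f'$ by the equations of the other root walls along which it has poles. The result lies in $\widetilde{\mathcal A}$, and the multiplier reduces to a unit of $R_\alpha$. So $R_\alpha A$ is graded, and (L) holds. ∎

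This completes the proofs of Theorems A and B.

## 8. Proof of Corollary C

We follow Bellamy's argument [Bel]. The variety $Y=\operatorname{Spec}A(G,M)$ is normal and of finite type [BDFRT, §4]. The inclusion $\mathcal T^W\subset\mathcal A$ induces a Poisson morphism
$$Y\longrightarrow Y'=\operatorname{Spec}\mathcal T_0^W,$$
which is birational by (L).

The abelian Coulomb branch $\operatorname{Spec}\mathcal T_0$ has symplectic singularities [Bel]. The group $W$ acts on it by Poisson automorphisms, since it acts on $\mathcal T$. So $Y'$ has symplectic singularities [Bea, Prop. 2.4].

Choose a resolution $\widetilde Y\to Y$ that maps to a resolution of $Y'$. The symplectic form of $Y'$ pulls back to a regular closed $2$-form $\omega$ on $\widetilde Y$. Hence $\omega$ is also regular on the smooth locus of $Y$.

On that locus $\omega$ is generically inverse to the Poisson bivector. Both are regular, so they are inverse everywhere. Thus $\omega$ is symplectic on the smooth locus of $Y$ and extends to a resolution. ∎
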